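\documentclass[a4paper,10pt]{amsart}

\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\usepackage[a4paper,margin=3cm]{geometry}

\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\lip}{lip}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\norm}[1]{\left\|{#1}\right\|}
\newcommand{\set}[1]{\left\{{#1}\right\}}
\newcommand{\duality}[1]{\left<{#1}\right>}
\newcommand{\lipfree}[1]{\mathcal{F}({#1})}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\sd}{\mathbin{\triangle}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
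\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\begin{document}

\title{Little H\"older spaces without the approximation property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every infinite-dimensional Banach space contains a purely 1-unrectifiable Cantor set $K$ such that, for all $0<\alpha\leq 1$, the little H\"older space $\lip_0(K^\alpha)$, the Lipschitz-free space $\lipfree{K^\alpha}$ and the H\"older space $\Lip_0(K^\alpha)$ fail the approximation property. This solves the approximation problem for little H\"older spaces, which goes back to work of Kalton, and the corresponding problem for free spaces over subsets of Hilbert space. The proof applies a reflection coupling to Gaussian averages of directional derivatives. It produces De Leeuw representations whose cost in a H\"older metric does not depend on the dimension.
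\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and preliminaries}\label{subsec:background}

Given a metric space $(M,d)$ with base point $0$, we write $\Lip_0(M)$ for the Banach space of real Lipschitz functions on $M$ that vanish at $0$, normed by the Lipschitz constant. The evaluations $\delta(x)$, $x\in M$, generate a predual $\lipfree{M}$ of this space, called the \emph{Lipschitz-free space}, and they satisfy $\norm{\delta(x)-\delta(y)}=d(x,y)$. For compact $M$, the \emph{little Lipschitz space} $\lip_0(M)$ is the closed subspace of all $f\in\Lip_0(M)$ such that
\[
\lim_{t\to0}\ \sup_{0<d(x,y)<t}\frac{|f(x)-f(y)|}{d(x,y)}=0 .
\]
By a \emph{gauge} we mean a continuous, concave and non-decreasing function $\omega:[0,\infty)\to[0,\infty)$ that vanishes at $0$ and nowhere else. Then $M_\omega=(M,\omega\circ d)$ is a metric space. If $\omega(t)=t^\alpha$, $0<\alpha\leq1$, we write $M^\alpha$ for $M_\omega$. When $\alpha<1$, the spaces $\Lip_0(M^\alpha)$ and $\lip_0(M^\alpha)$ are the classical H\"older and little H\"older spaces.

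A Banach space $Z$ has the \emph{approximation property} (AP) if its identity operator can be approximated by finite-rank operators, uniformly on compact sets. If the approximating operators can be taken to be uniformly bounded, or to have norm at most $1$, then $Z$ has the \emph{bounded} or the \emph{metric} approximation property (BAP or MAP), respectively.

Little H\"older spaces have much in common with $c_0$. Let $K$ be an infinite compact metric space and let $\alpha<1$. Then $\lip_0(K^\alpha)$ is isomorphic to $c_0$ if $K=[0,1]$ \cite{Ciesielski} and, more generally, if $K\subset\RR^n$ \cite{BFT,Weaver}. Kalton \cite{Kalton} showed that this is false for general $K$. He also proved that $\lip_0(K^\alpha)$ always embeds almost isometrically into $c_0$, and that its dual, which is $\lipfree{K^\alpha}$, always has the Schur property. His work left the following question open; see \cite{Godefroy_survey,Weaver} for accounts of this circle of problems.

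\begin{question}\label{qu:holder}
Let $K$ be a compact metric space and let $0<\alpha<1$. Must $\lip_0(K^\alpha)$, or its dual $\lipfree{K^\alpha}$, have the AP?
\end{question}

By a theorem of Grothendieck, the AP and the MAP are equivalent for separable dual spaces \cite[Section 1.e]{LT}, so for $\lipfree{K^\alpha}$ the question can equally be put in terms of the MAP. Its natural setting is described by the next result. A metric space is \emph{purely 1-unrectifiable} if no compact subset of $\RR$ having positive measure admits a bi-Lipschitz embedding into it.

\begin{theorem}[{\cite[Theorem B]{AGPP}}]\label{th:AGPP}
A compact metric space $K$ is purely 1-unrectifiable if and only if $\lipfree{K}$ is a dual space, and in this case $\lipfree{K}=\lip_0(K)^*$.
\end{theorem}

Thus a weaker problem than finding a counterexample to Question \ref{qu:holder} is to find any compact, purely 1-unrectifiable space whose free space fails the AP.

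There are positive results under additional hypotheses. The space $\lipfree{M}$ has the MAP if $M$ is countable and compact \cite{Dalet}, and it has the BAP if $M$ is doubling \cite{LP}. A Banach space $X$ has the BAP if and only if $\lipfree{X}$ does \cite{GK}. In the other direction, Godefroy and Ozawa \cite{GO} found a compact convex set whose free space fails the AP, and H\'ajek, Lancien and Perneck\'a \cite{HLP} found a Cantor set with this property. Both examples are taken inside a Banach space that fails the AP, and both recover that space by differentiating Lipschitz functions along lines. Very recently, a uniformly discrete space was constructed whose free space fails the BAP \cite{OpenAI}, answering another question of Kalton. That space is not compact, and its free space does have the AP.

These results also leave a second question unanswered.

\begin{question}\label{qu:subsets}
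Does $\lipfree{M}$ have the AP for every subset $M$ of $\ell_2$? Is there any infinite-dimensional Banach space all of whose subsets have this property?
\end{question}

We answer both questions in the negative, by means of a single construction.

\begin{theorem}\label{th:main}
Every infinite-dimensional Banach space $X$ contains a purely 1-unrectifiable set $K$, homeomorphic to the Cantor set, with the following property. Whenever $\omega$ is a gauge satisfying
\begin{equation}\label{eq:gauge}
\sum_{n=1}^\infty n^3\omega(2^{-n})<\infty,
\end{equation}
the spaces $\lip_0(K_\omega)$, $\lipfree{K_\omega}$ and $\Lip_0(K_\omega)$ fail the AP. In particular, $\lip_0(K^\alpha)$, $\lipfree{K^\alpha}$ and $\Lip_0(K^\alpha)$ fail the AP for every $0<\alpha\leq1$.
\end{theorem}

To our knowledge, no counterexample to Question \ref{qu:holder} was known for any exponent $\alpha<1$, and no compact, purely 1-unrectifiable space was known whose free space fails the AP.

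All Banach spaces below are real. In Euclidean spaces, the inner product and norm are written $v\cdot w$ and $|v|$. We reserve $\duality{\cdot,\cdot}$ for the duality between a Banach space and its dual.

\subsection{De Leeuw representations and shared coordinates}\label{subsec:DeLeeuw}

Let $\wt{M}$ be the set of pairs of distinct points of $M$. Following De Leeuw \cite{DeLeeuw}, one represents functionals on $\Lip_0(M)$ by integrating difference quotients against measures on the Stone-\v Cech compactification $\beta\wt{M}$. A positive Radon measure $\mu$ that is concentrated on $\wt{M}$ represents the element
\[
m=\int_{\wt{M}}\frac{\delta(x)-\delta(y)}{d(x,y)}\,d\mu(x,y)\in\lipfree{M}.
\]
Derivatives, on the other hand, correspond to measures that lie over the diagonal of $M\times M$.

An element has many representations. Smith \cite{Smith} compares them by means of the cone of functions $g\in C(\beta\wt{M})$ for which $d\cdot g$ obeys the triangle inequality: he writes $\mu\preccurlyeq\nu$ if $\int g\,d\mu\leq\int g\,d\nu$ for all such $g$. The basic way to descend in this quasi-order is to \emph{eliminate a shared coordinate}, that is, to replace the pairs $(x,z)$ and $(z,y)$ by the pair $(x,y)$. Descending never increases the mass over the diagonal, and it leads to representations whose marginals are, away from the diagonal, mutually singular \cite[Sections 3.3, 4.4 and 4.5]{Smith}. This theory was used to solve the extreme point problem for free spaces \cite{APS}.

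We note that the same quasi-order governs changes of gauge. With $m$ and $\mu$ as above,
\begin{equation}\label{eq:cost}
\norm{m}_{\lipfree{M_\omega}}\leq\int_{\wt{M}}g_\omega\,d\mu,\qquad\text{where}\quad g_\omega=\frac{\omega\circ d}{d},
\end{equation}
provided the integral is finite. The function $d\cdot g_\omega$ obeys the triangle inequality, so eliminating shared coordinates improves \eqref{eq:cost} for all gauges at once. For H\"older gauges the improvement can be infinite, because $g_\omega$ blows up at the diagonal. Here is the model case.

\begin{example}\label{ex:gaussian}
Let $\xi$ be a standard real Gaussian variable. For $f\in\Lip_0(\RR)$, integration by parts and symmetry give
\[
\EE f'(\xi)=\EE[\xi f(\xi)]=\EE\big[\xi^+(f(\xi)-f(-\xi))\big].
\]
The expression on the left is a limit of representations by chains of short segments, each of which shares a coordinate with the next. If the segments have length $t$ and $\omega(s)=s^\alpha$, then the cost \eqref{eq:cost} is of order $t^{\alpha-1}$, which is unbounded when $\alpha<1$. In the expression on the right, first coordinates are positive and second coordinates are negative, so no shared coordinate is left. Its cost is $\EE[\xi^+|2\xi|^\alpha]<\infty$.

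Now let $\xi$ be a standard Gaussian vector in $\RR^N$, let $|v|=1$, and give $\RR^N$ an arbitrary norm $\norm{\cdot}$. Carrying out the same elimination on every line parallel to $v$ pairs $\xi$ with its reflection $\xi-2(\xi\cdot v)v$. It follows that the functional $f\mapsto\EE[(\xi\cdot v)f(\xi)]$ has norm at most $\norm{v}^\alpha$ on the $\alpha$-H\"older functions, whatever the value of $N$.
\end{example}

The functional in this example depends linearly on $v$, and it is small as soon as $\norm{v}$ is much smaller than $|v|$. These two facts drive the proof. Our representations are explicit, and the passage to reflected pairs resembles the elimination of shared coordinates in \cite{Smith}.

\subsection{Relationship with earlier constructions}\label{subsec:earlier}

Several ingredients are borrowed. Testing the AP against a telescoping sequence of normalised traces is Enflo's idea \cite{Enflo}. Section \ref{sec:traces} is a variant of Davie's probabilistic version of his argument \cite{Davie}, with random orthonormal bases in the place of characters. Averages of directional derivatives were used to lift vectors linearly to free spaces by Godefroy and Kalton \cite{GK}, and they underlie \cite{GO,HLP}. Pairing a Gaussian vector with its mirror image is the familiar reflection coupling from probability theory. Finally, Lemma \ref{lm:lift} is a weighted form of the $\mathbb{Z}/2\mathbb{Z}$-homology cover and its wall metric, which Arzhantseva, Guentner and \v Spakula \cite{AGS} used to obtain coarse embeddings into Hilbert space.

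\subsection{Plan of the paper}

Section \ref{sec:traces} contains the linear algebra, and ends with a criterion for the failure of the AP. The set $K$ is built in Section \ref{sec:K}, together with a linear family of locally constant functions on it. In Section \ref{sec:reps} we introduce the matching family of free space elements, and estimate their norms using representations modelled on Example \ref{ex:gaussian}. Theorem \ref{th:main} and its consequences are proved in Section \ref{sec:main}.

\section{Traces and the approximation property}\label{sec:traces}

\subsection{A sequence of orthonormal bases}

Fix mutually orthogonal subspaces $V_n$, $n\geq1$, of a Hilbert space, with $\dim V_n=2^n$. Let $V$ be their linear span (not closed), and let $P_n$ be the orthogonal projection onto $V_n$. Set
\[
W_n=V_n\opl V_{n+1}\qquad\text{and}\qquad A_n=3P_n-\tfrac32P_{n+1}.
\]
Then $\dim W_n=3\cdot2^n$, the operator $A_n$ has trace zero, and
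\begin{equation}\label{eq:A}
\tfrac32\leq|A_n\theta|\leq3\quad\text{for every unit vector }\theta\in W_n.
\end{equation}

We use L\'evy's concentration inequality in the following form (see \cite{MS}). There is a universal constant $c>0$ such that, if $\theta$ is uniformly distributed on the unit sphere of $\RR^N$ and $g$ is an $L$-Lipschitz function on that sphere with mean zero, then
\begin{equation}\label{eq:Levy}
\PP(|g(\theta)|>t)\leq2\exp(-cNt^2/L^2),\quad t>0.
\end{equation}

\begin{lemma}\label{lm:bases}
There exist orthonormal bases $\Theta_n$ of $W_n$, $n\geq1$, and a constant $C_0$, such that
\[
|A_n\theta\cdot\theta'|\leq C_02^{-n/4}\quad\text{whenever $n,m\geq1$, $\theta\in\Theta_n$ and $\theta'\in\Theta_m$.}
\]
\end{lemma}

\begin{proof}
The inner product vanishes unless $|m-n|\leq1$. Choose the bases independently at random, according to the Haar measures of the orthogonal groups. Fix $n$, and consider a member $\theta$ of $\Theta_n$ and a member $\theta'$ of $\Theta_m$, where $|m-n|\leq1$.

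If these are the same member, apply \eqref{eq:Levy} to $\theta\mapsto A_n\theta\cdot\theta$. This function is $6$-Lipschitz, and it has mean zero because $A_n$ has trace zero. Otherwise, conditionally on $\theta$, the vector $\theta'$ is uniformly distributed on the unit sphere of $W_n\cap\theta^\perp$ (if $m=n$) or of $W_m$ (if $m\neq n$). These spaces have dimension at least $2^n$, and we apply \eqref{eq:Levy} to the linear function $\theta'\mapsto A_n\theta\cdot\theta'$, which is $3$-Lipschitz. In all cases
\[
\PP\big(|A_n\theta\cdot\theta'|>2^{-n/4}\big)\leq2\exp(-c2^{n/2}/36).
\]
For each $n$ there are at most $32\cdot4^n$ pairs to consider. By the Borel-Cantelli lemma, almost surely the desired inequality holds with constant $1$ for all but finitely many $n$. We fix such an outcome and increase the constant to cover the remaining values of $n$.
\end{proof}

These bases are fixed from now on, and we put $\Theta_0=\varnothing$.

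\subsection{A criterion for the failure of the AP}

Let $\Sigma_n$ be an orthonormal basis of $V_n$. Given a bilinear form $B$ on $V\times V$, define its normalised traces
\[
\tau_n(B)=2^{-n}\sum_{z\in\Sigma_n}B(z,z).
\]
The trace of the form $(v,w)\mapsto B(v,A_nw)$ on $W_n$ can be computed using either of the orthonormal bases $\Sigma_n\cup\Sigma_{n+1}$ and $\Theta_n$. Comparing the two results gives
\begin{equation}\label{eq:telescope}
\tau_n(B)-\tau_{n+1}(B)=\frac{1}{3\cdot2^n}\sum_{\theta\in\Theta_n}B(\theta,A_n\theta).
\end{equation}

\begin{proposition}[{cf.~\cite{Davie,Enflo}}]\label{pr:criterion}
Let $F$ be a Banach space, and let $v\mapsto u(v)\in F$ and $v\mapsto f_v\in F^*$ be linear maps defined on $V$. Let $a_n,b_n>0$ satisfy
\[
\norm{f_\theta}\leq a_n\quad\text{and}\quad\norm{u(A_n\theta)}\leq b_n,\qquad\theta\in\Theta_n.
\]
Suppose that
\begin{enumerate}[label={\upshape{(\roman*)}}]
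\item\label{it:c1} $\sum_na_nb_n<\infty$;
\item\label{it:c2} $2^{-n/2}a_n\to0$ and $\sup_{|v|\leq1}\norm{u(v)}<\infty$;
\item\label{it:c3} $2^{-n}\sum_{z\in\Sigma_n}\duality{f_z,u(z)}\to1$.
\end{enumerate}
Then $F$ fails the AP, and so does every closed subspace $Z$ of $F^*$ that contains $f_v$ for all $v\in V$.
\end{proposition}

\begin{proof}
Given a bounded operator $T$ on $Z$, set $B_T(v,w)=\duality{Tf_v,u(w)}$. Given one on $F$, set instead $B_T(v,w)=\duality{f_v,Tu(w)}$. In both cases $\tau_n(B_I)\to1$ by \ref{it:c3}.

We claim that $\tau_n(B_T)\to0$ whenever $T$ has finite rank. By linearity we can assume that the rank is one. Then, in both cases, $B_T(v,w)=\lambda(v)\kappa(w)$, where $\lambda$ and $\kappa$ are linear functionals on $V$. By \ref{it:c2}, there is a constant $C$ such that $|\lambda(v)|\leq C\norm{f_v}$ and $|\kappa(w)|\leq C|w|$. The Euclidean norm of $\lambda$ on $V_n$ is at most its Euclidean norm on $W_n$, so
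\[
\sum_{z\in\Sigma_n}\lambda(z)^2\leq\sum_{\theta\in\Theta_n}\lambda(\theta)^2\leq3\cdot2^nC^2a_n^2,
\qquad\text{while}\qquad
\sum_{z\in\Sigma_n}\kappa(z)^2\leq C^2.
\]
By the Cauchy-Schwarz inequality, $|\tau_n(B_T)|\leq\sqrt3\,C^22^{-n/2}a_n\to0$, which proves the claim.

Using \ref{it:c1}, choose positive numbers $\gamma_n\to\infty$ such that $S:=\sum_n\gamma_na_nb_n<\infty$. The set
\[
L=\set{0}\cup\set{f_z:z\in\Sigma_1}\cup\set{(\gamma_na_n)^{-1}f_\theta:n\geq1,\ \theta\in\Theta_n}
\]
is compact in $Z$, as it consists of a null sequence and its limit. Summing \eqref{eq:telescope}, we find that every bounded operator $T$ on $Z$ satisfies
\[
|\tau_N(B_T)|\leq\Big(\max_{z\in\Sigma_1}\norm{u(z)}+S\Big)\sup_{g\in L}\norm{Tg},\quad N\geq1.
\]
Apply this to $I-T$, where $T$ has finite rank, and let $N\to\infty$. The left hand side tends to $1$. Therefore $\sup_{g\in L}\norm{g-Tg}$ has a positive lower bound that does not depend on $T$, and $Z$ fails the AP.

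For $F$, use the compact set
\[
L'=\set{0}\cup\set{u(z):z\in\Sigma_1}\cup\set{(\gamma_nb_n)^{-1}u(A_n\theta):n\geq1,\ \theta\in\Theta_n}.
\]
This time \eqref{eq:telescope} gives $|\tau_N(B_T)|\leq(\max_{z\in\Sigma_1}\norm{f_z}+S)\sup_{m\in L'}\norm{Tm}$, and we conclude in the same way.
\end{proof}

\section{The compact set \texorpdfstring{$K$}{K}}\label{sec:K}

\subsection{Rounding Gaussian vectors}\label{subsec:rounding}

Gaussian measures do not have compact support, so our first task is to replace each $V_n$ by a finite set. Define
\[
D_n=\set{x\in V_n:|x\cdot\theta|\leq n\text{ for all }\theta\in\Theta_{n-1}\cup\Theta_n}.
\]
This set is compact, because $V_n$ lies in the span of $\Theta_n$. Choose a finite set $Q_n\subset D_n$ that contains $0$ and at least one other point, such that every point of $D_n$ is within Euclidean distance $2^{-n}$ of $Q_n$. Let $q_n:V_n\to Q_n$ be a Borel nearest point map. Then
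\begin{equation}\label{eq:rounding}
|q_n(x)-x|\leq2^{-n}\quad\text{for }x\in D_n,\qquad\text{and}\qquad|q_n(x)-x|\leq|x|\quad\text{for }x\in V_n.
\end{equation}

Let $\xi_n$ be a standard Gaussian vector in $V_n$. There are at most $\frac92\cdot2^n$ constraints in the definition of $D_n$, and each $\xi_n\cdot\theta$ is a centred Gaussian variable of variance at most $1$. Hence
\begin{equation}\label{eq:tail}
\PP(\xi_n\notin D_n)\leq9\cdot2^ne^{-n^2/2}.
\end{equation}

We equip $W_n$ with the norm
\[
\norm{y}_n=\max_{\theta\in\Theta_n}|y\cdot\theta|,
\]
and regard $Y_n=Q_n+Q_{n+1}\subset W_n$ as a finite metric space under this norm. If $y\in Y_n$ then $\norm{y}_n\leq n+(n+1)\leq3n$, so the diameter of $Y_n$ is at most $6n$.

\subsection{Lifting finite metric spaces to Euclidean space}\label{subsec:lift}

We cannot expect the spaces $Y_n$ to embed well into Euclidean space. The next lemma replaces each of their points by a finite fibre. After this, any two nearby fibres can be matched by short Euclidean steps, while distant fibres stay apart.

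\begin{lemma}[{cf.~\cite{AGS}}]\label{lm:lift}
Let $(Y,\rho)$ be a finite metric space. There exist a non-empty finite set $\mathcal{C}$, permutations $\pi_{y,y'}$ of $\mathcal{C}$ for $y,y'\in Y$, and a map $\varphi$ from $Y\times\mathcal{C}$ into the unit ball of a finite-dimensional Euclidean space, such that for all $y,y'\in Y$ and $c,c'\in\mathcal{C}$:
\begin{enumerate}[label={\upshape{(\roman*)}}]
\item\label{it:l1} $\varphi$ is injective and $|\varphi(y,c)-\varphi(y',c')|\leq1$;
\item\label{it:l2} $\min\set{1,\rho(y,y')}\leq2|\varphi(y,c)-\varphi(y',c')|^2$;
\item\label{it:l3} $|\varphi(y,c)-\varphi(y',\pi_{y,y'}(c))|^2\leq\rho(y,y')$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal{C}$ be the set of all graphs on $Y$, each regarded as a set of unordered pairs. Write $\partial c$ for the set of vertices having odd degree in $c$, so that $\partial(c\sd c')=\partial c\sd\partial c'$. Let $\pi_{y,y}$ be the identity. For $y\neq y'$, let $\pi_{y,y'}$ add the edge $\set{y,y'}$ if it is absent and delete it if it is present.

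Give the point $(y,c)$ the label $\partial c\sd\set{y}$, and define
\[
h((y,c),(y',c'))=\sum_{\set{s,t}\in c\sd c'}\rho(s,t)+
\begin{cases}0&\text{if the two labels agree,}\\1&\text{otherwise.}\end{cases}
\]
If this quantity vanishes then $c=c'$, and equality of the labels gives $y=y'$. The points $(y,c)$ and $(y',\pi_{y,y'}(c))$ have the same label, so
\begin{equation}\label{eq:h_upper}
h((y,c),(y',\pi_{y,y'}(c)))=\rho(y,y').
\end{equation}
Moreover,
\begin{equation}\label{eq:h_lower}
h((y,c),(y',c'))\geq\min\set{1,\rho(y,y')}.
\end{equation}
This is clear if $y=y'$ or if the labels differ. In the remaining case, $y$ and $y'$ are the only vertices of odd degree in $c\sd c'$. Every component of a finite graph has an even number of such vertices, so $c\sd c'$ contains a path from $y$ to $y'$, and \eqref{eq:h_lower} follows from the triangle inequality.

The kernel $e^{-h}$ is a finite product of kernels of the form $e^{-t}+(1-e^{-t})\mathbf{1}_R$, where $t\geq0$ and $R$ is an equivalence relation on $Y\times\mathcal{C}$. Each of these is positive semidefinite, and hence so is $e^{-h}$, by the Schur product theorem. Therefore we can find vectors $\varphi(a)$, $a\in Y\times\mathcal{C}$, with $\varphi(a)\cdot\varphi(a')=\frac12e^{-h(a,a')}$. They lie in the unit ball and satisfy
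\[
|\varphi(a)-\varphi(a')|^2=1-e^{-h(a,a')}.
\]
This gives \ref{it:l1}. As $\frac12\min\set{1,t}\leq1-e^{-t}\leq t$ for $t\geq0$, statements \ref{it:l2} and \ref{it:l3} follow from \eqref{eq:h_lower} and \eqref{eq:h_upper}.
\end{proof}

Applying the lemma to each $Y_n$, we obtain sets $\mathcal{C}_n$, permutations $\pi^n_{y,y'}$, Euclidean spaces $H_n$ and maps $\varphi_n:Y_n\times\mathcal{C}_n\to H_n$.

\subsection{Definition and basic properties of \texorpdfstring{$K$}{K}}\label{subsec:K}

Let $X$ be an infinite-dimensional Banach space. It contains a basic sequence with basis constant at most $2$ \cite[Section 1.a]{LT}. By Dvoretzky's theorem, every normed space of sufficiently large dimension has a subspace that is $2$-isomorphic to $H_n$ \cite{MS}. We apply this to the spans of long successive blocks of the basic sequence. This produces linear maps $J_n:H_n\to X$ that satisfy $|h|\leq\norm{J_nh}\leq2|h|$, and whose ranges are supported on successive blocks.

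Consider the Cantor space
\[
\Omega=\prod_{n=1}^\infty(Q_n\times\mathcal{C}_n).
\]
For $p=(x_n,c_n)_{n\geq1}\in\Omega$, write $y_n(p)=x_n+x_{n+1}\in Y_n$ and $\psi_n(p)=\varphi_n(y_n(p),c_n)\in H_n$.

\begin{definition}\label{df:K}
Let $K\subset X$ be the image of the map $\iota:\Omega\to X$ given by
\[
\iota(p)=\sum_{n=1}^\infty n^{-2}J_n\psi_n(p).
\]
\end{definition}

The series converges uniformly, so $\iota$ is continuous. Write $d(p,p')=\norm{\iota(p)-\iota(p')}$. The projection onto a block of the basic sequence has norm at most $4$. Together with Lemma \ref{lm:lift} \ref{it:l1}, this gives
\begin{equation}\label{eq:metric}
\tfrac14\sup_nn^{-2}|\psi_n(p)-\psi_n(p')|\leq d(p,p')\leq2\sum_{n=1}^\infty n^{-2}|\psi_n(p)-\psi_n(p')|\leq4.
\end{equation}
Since $\psi_n(p)$ determines $x_n$ and $c_n$, the map $\iota$ is injective. It is therefore a homeomorphism, and we use it to identify $\Omega$ with $K$. As base point we take any point for which $x_n=0$ for all $n$.

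\begin{proposition}\label{pr:p1u}
The set $K$ is purely 1-unrectifiable.
\end{proposition}

\begin{proof}
The partial sums of the series in Definition \ref{df:K} are locally constant on $K$, are $2$-Lipschitz, and converge to $\iota$. Composing one of them with a norming functional, we obtain for any $p,p'\in K$ a locally constant $2$-Lipschitz function $g:K\to\RR$ such that $g(p)-g(p')\geq\frac12d(p,p')$.

Suppose that $E\subset\RR$ is compact and has positive Lebesgue measure, and that $\gamma:E\to K$ satisfies $L^{-1}|s-t|\leq d(\gamma(s),\gamma(t))\leq L|s-t|$ for all $s,t\in E$. Given $s<t$ in $E$, choose $g$ as above for the points $\gamma(t)$ and $\gamma(s)$, and extend $g\circ\gamma$ to a $2L$-Lipschitz function on $\RR$. The derivative of the extension vanishes almost everywhere on $E$, because $g\circ\gamma$ is locally constant. Hence
\[
\frac{t-s}{2L}\leq g(\gamma(t))-g(\gamma(s))\leq2L\cdot\mathrm{Leb}([s,t]\setminus E).
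\]
This is impossible when $s$ is a density point of $E$ and $t$ is close enough to $s$.
\end{proof}

Now we define the functions to which Proposition \ref{pr:criterion} will be applied. Given $v\in V$, set
\[
f_v(p)=\sum_{n=1}^\infty x_n\cdot v,\qquad p=(x_n,c_n)_{n\geq1}\in K.
\]
Only finitely many coordinates are involved, so $f_v$ is locally constant. It vanishes at the base point and depends linearly on $v$.

\begin{proposition}\label{pr:functions}
Let $\omega$ be a gauge. Then $f_v\in\lip_0(K_\omega)$ for all $v\in V$, and
\[
\norm{f_\theta}_{\Lip_0(K_\omega)}\leq\frac{192}{\omega(4)}\,n^3,\quad\theta\in\Theta_n.
\]
\end{proposition}

\begin{proof}
Let $\theta\in\Theta_n$ and $p,p'\in K$, and put $r=\norm{y_n(p)-y_n(p')}_n\leq6n$. Observe that $f_\theta(p)=y_n(p)\cdot\theta$. By Lemma \ref{lm:lift} \ref{it:l1} and \ref{it:l2}, and by \eqref{eq:metric},
\[
|f_\theta(p)-f_\theta(p')|\leq r\leq6n\min\set{1,r}\leq12n|\psi_n(p)-\psi_n(p')|\leq48n^3d(p,p').
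\]
Concavity gives $t\leq4\omega(t)/\omega(4)$ for $0\leq t\leq4$, and the stated bound follows. Every $f_v$ is a linear combination of such functions, so it belongs to $\Lip_0(K_\omega)$. Being locally constant on a compact space, it takes equal values at any two sufficiently close points. Thus $f_v\in\lip_0(K_\omega)$.
\end{proof}

\section{Representations obtained by reflection}\label{sec:reps}

\subsection{A linear family of free space elements}

Throughout this section we fix a gauge $\omega$. Let $\xi_n$ be a standard Gaussian vector in $V_n$ and let $c_n$ be uniformly distributed on $\mathcal{C}_n$, with all of these variables independent. Write $\xi=(\xi_n)$, $c=(c_n)$ and $\xi\cdot v=\sum_n\xi_n\cdot v$ for $v\in V$. Then
\[
\mathbf{p}=(q_n(\xi_n),c_n)_{n\geq1}
\]
is a random point of $K$. The map $\delta:K\to\lipfree{K_\omega}$ is continuous and is bounded by $\omega(4)$. Therefore the Bochner integral
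\[
u(v)=\EE[(\xi\cdot v)\,\delta(\mathbf{p})]\in\lipfree{K_\omega},\quad v\in V,
\]
exists, depends linearly on $v$, and satisfies
\begin{equation}\label{eq:u_bounded}
\norm{u(v)}\leq\omega(4)|v|.
\end{equation}

Without the rounding, $\duality{f_v,u(w)}$ would equal $v\cdot w$. We check that rounding does not affect the limit of the traces.

\begin{lemma}\label{lm:trace}
We have $2^{-n}\sum_{z\in\Sigma_n}\duality{f_z,u(z)}\to1$.
\end{lemma}

\begin{proof}
The sum equals
\[
\sum_{z\in\Sigma_n}\EE[(\xi_n\cdot z)(q_n(\xi_n)\cdot z)]=\EE[\xi_n\cdot q_n(\xi_n)]=2^n+\EE[\xi_n\cdot(q_n(\xi_n)-\xi_n)].
\]
Recall that $\EE|\xi_n|\leq2^{n/2}$ and $\EE|\xi_n|^4\leq3\cdot4^n$. By \eqref{eq:rounding} and the Cauchy-Schwarz inequality,
\[
\big|\EE[\xi_n\cdot(q_n(\xi_n)-\xi_n)]\big|\leq2^{-n}\EE|\xi_n|+\EE\big[|\xi_n|^2\mathbf{1}_{\set{\xi_n\notin D_n}}\big]\leq2^{-n/2}+\sqrt3\cdot2^n\,\PP(\xi_n\notin D_n)^{1/2}.
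\]
Now divide by $2^n$ and use \eqref{eq:tail}.
\end{proof}

\subsection{The reflection coupling}

The bound \eqref{eq:u_bounded} comes from a representation in which every pair has the base point as a coordinate. It is much too weak for Proposition \ref{pr:criterion} \ref{it:c1}. We improve it by a reflection, so that the positive part of $u(v)$ is matched directly with the negative part, as in Example \ref{ex:gaussian}.

Fix a non-zero vector $v\in W_n$. Define $\xi'=(\xi'_k)$ by
\[
\xi'_k=\xi_k-\frac{2\,\xi\cdot v}{|v|^2}P_kv .
\]
In other words, we reflect $\xi_n+\xi_{n+1}$ in the hyperplane of $W_n$ orthogonal to $v$, and leave the other components alone. For $m\geq1$, set
\[
y_m=q_m(\xi_m)+q_{m+1}(\xi_{m+1}),\qquad y'_m=q_m(\xi'_m)+q_{m+1}(\xi'_{m+1}),\qquad c'_m=\pi^m_{y_m,y'_m}(c_m),
\]
and let $\mathbf{p}'=(q_m(\xi'_m),c'_m)_{m\geq1}\in K$.

\begin{proposition}\label{pr:representation}
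With this notation,
\begin{equation}\label{eq:representation}
u(v)=\EE\big[(\xi\cdot v)^+(\delta(\mathbf{p})-\delta(\mathbf{p}'))\big].
\end{equation}
Moreover,
\begin{equation}\label{eq:step}
d(\mathbf{p},\mathbf{p}')\leq2\sum_{m\geq1,\ |m-n|\leq1}\norm{y_m-y'_m}_m^{1/2}.
\end{equation}
\end{proposition}

\begin{proof}
The sequence $\xi'$ has the same law as $\xi$. Conditionally on $\xi$, each $c'_m$ is the image of $c_m$ under a fixed permutation. So $c'=(c'_m)$ has the same law as $c$ and is independent of $\xi$, and hence also of $\xi'$. It follows that $(\xi',\mathbf{p}')$ and $(\xi,\mathbf{p})$ have the same law. Since $\xi'\cdot v=-\xi\cdot v$, we get
\[
\EE[(\xi\cdot v)^-\delta(\mathbf{p})]=\EE[(\xi'\cdot v)^-\delta(\mathbf{p}')]=\EE[(\xi\cdot v)^+\delta(\mathbf{p}')],
\]
which proves \eqref{eq:representation}.

By Lemma \ref{lm:lift} \ref{it:l3}, $|\psi_m(\mathbf{p})-\psi_m(\mathbf{p}')|^2\leq\norm{y_m-y'_m}_m$ for every $m$. If $|m-n|\geq2$ then $y_m=y'_m$. Thus \eqref{eq:step} follows from \eqref{eq:metric}.
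\end{proof}

In the language of Section \ref{subsec:DeLeeuw}, equation \eqref{eq:representation} says that $u(v)$ has the positive De Leeuw representation
\[
\mu_v(A)=\EE\big[(\xi\cdot v)^+d(\mathbf{p},\mathbf{p}')\mathbf{1}_A(\mathbf{p},\mathbf{p}')\big],\quad A\subset\wt{K}\text{ Borel}.
\]
This measure does not depend on $\omega$. Its cost \eqref{eq:cost} gives
\begin{equation}\label{eq:u_cost}
\norm{u(v)}_{\lipfree{K_\omega}}\leq\EE\big[(\xi\cdot v)^+\,\omega(d(\mathbf{p},\mathbf{p}'))\big].
\end{equation}
We can now prove the estimate on which Theorem \ref{th:main} depends.

\begin{proposition}\label{pr:small}
There is a constant $C_\omega$ such that
\[
\norm{u(A_n\theta)}_{\lipfree{K_\omega}}\leq C_\omega\big(\omega(2^{-n/10})+2^{-n}\big),\quad n\geq1,\ \theta\in\Theta_n.
\]
\end{proposition}

\begin{proof}
Apply the construction above to $v=A_n\theta$. By \eqref{eq:A}, $1\leq|v|\leq3$. Let $\mathcal{E}$ be the event that
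\[
\xi_n,\xi'_n\in D_n,\qquad\xi_{n+1},\xi'_{n+1}\in D_{n+1}\qquad\text{and}\qquad|\xi\cdot v|\leq n|v|.
\]
By \eqref{eq:tail} and the Gaussian tail bound,
\[
\PP(\mathcal{E}^c)\leq(18\cdot2^n+18\cdot2^{n+1}+2)e^{-n^2/2}\leq C_14^{-n}
\]
for a universal constant $C_1$.

Let $|m-n|\leq1$ and $\theta'\in\Theta_m$. The vector $\theta'$ is orthogonal to $V_k$ unless $k\in\set{m,m+1}$, and $\xi_k=\xi'_k$ unless $k\in\set{n,n+1}$. Therefore
\[
(y_m-y'_m)\cdot\theta'=\sum_{k=1}^\infty(q_k(\xi_k)-q_k(\xi'_k))\cdot\theta'=\sum_{k=n}^{n+1}(q_k(\xi_k)-q_k(\xi'_k))\cdot\theta'.
\]
On $\mathcal{E}$, by \eqref{eq:rounding}, the last sum differs by at most $3\cdot2^{-n}$ from
\[
\sum_{k=n}^{n+1}(\xi_k-\xi'_k)\cdot\theta'=\frac{2\,\xi\cdot v}{|v|^2}\;v\cdot\theta'.
\]
By Lemma \ref{lm:bases}, this expression has modulus at most $2nC_02^{-n/4}$ on $\mathcal{E}$. Taking the maximum over $\theta'$, we obtain
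\[
\norm{y_m-y'_m}_m\leq2nC_02^{-n/4}+3\cdot2^{-n}\leq C_22^{-n/5}\quad\text{on }\mathcal{E},
\]
where $C_2\geq1$ depends only on $C_0$. By \eqref{eq:step}, it follows that $d(\mathbf{p},\mathbf{p}')\leq C_32^{-n/10}$ on $\mathcal{E}$, where $C_3=6\sqrt{C_2}$.

Off $\mathcal{E}$ we use the bound $d\leq4$ and the Cauchy-Schwarz inequality. Then \eqref{eq:u_cost} yields
\[
\norm{u(v)}\leq|v|\,\omega(C_32^{-n/10})+|v|\,\omega(4)\,\PP(\mathcal{E}^c)^{1/2}\leq3C_3\,\omega(2^{-n/10})+3\omega(4)\sqrt{C_1}\,2^{-n},
\]
where the last step uses the concavity of $\omega$.
\end{proof}

\section{The main theorem and applications}\label{sec:main}

\subsection{Failure of the approximation property}

It remains to put the estimates together.

\begin{proof}[Proof of Theorem \ref{th:main}]
Let $K\subset X$ be the set in Definition \ref{df:K}. It is homeomorphic to the Cantor set, it is purely 1-unrectifiable by Proposition \ref{pr:p1u}, and no gauge was involved in its construction.

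Let $\omega$ satisfy \eqref{eq:gauge}. We apply Proposition \ref{pr:criterion} to $F=\lipfree{K_\omega}$ and the maps $v\mapsto f_v$ and $v\mapsto u(v)$. By Propositions \ref{pr:functions} and \ref{pr:small}, we can take
\[
a_n=\frac{192}{\omega(4)}\,n^3\qquad\text{and}\qquad b_n=C_\omega\big(\omega(2^{-n/10})+2^{-n}\big).
\]
Grouping the indices into blocks of ten, we see that
\[
\sum_{n=1}^\infty n^3\omega(2^{-n/10})\leq10\sum_{k=0}^\infty(10k+9)^3\omega(2^{-k})<\infty,
\]
so hypothesis \ref{it:c1} holds. Hypothesis \ref{it:c2} follows from the formula for $a_n$ and from \eqref{eq:u_bounded}, and hypothesis \ref{it:c3} is Lemma \ref{lm:trace}. Hence $\lipfree{K_\omega}$ fails the AP. By Proposition \ref{pr:functions}, the spaces $\lip_0(K_\omega)$ and $\Lip_0(K_\omega)$ contain every $f_v$, so they fail the AP too. Finally, $\omega(t)=t^\alpha$ satisfies \eqref{eq:gauge} for all $0<\alpha\leq1$.
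\end{proof}

\subsection{Consequences and a remaining question}

Taking $X=\ell_2$ and using Theorem \ref{th:AGPP}, we obtain the following statement at once.

\begin{corollary}
There is a compact subset $K$ of $\ell_2$ such that $\lipfree{K}$ is a separable dual space, and both $\lipfree{K}$ and its predual $\lip_0(K)$ fail the AP.
\end{corollary}

Next, the hypothesis on $X$ in Theorem \ref{th:main} cannot be weakened, and so we have a characterisation of finite-dimensional spaces.

\begin{corollary}\label{co:dichotomy}
Let $X$ be a Banach space and let $0<\alpha\leq1$. The following are equivalent.
\begin{enumerate}[label={\upshape{(\roman*)}}]
\item\label{it:d1} $X$ is finite-dimensional;
\item\label{it:d2} $\lipfree{M^\alpha}$ has the BAP for every non-empty $M\subset X$;
\item\label{it:d3} $\lipfree{K^\alpha}$ has the AP for every non-empty compact $K\subset X$.
\end{enumerate}
If $\alpha<1$, they are also equivalent to
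\begin{enumerate}[label={\upshape{(\roman*)}},start=4]
\item\label{it:d4} $\lip_0(K^\alpha)$ has the AP for every non-empty compact $K\subset X$.
\end{enumerate}
\end{corollary}

\begin{proof}
If \ref{it:d1} holds then every $M^\alpha$ is doubling, and free spaces over doubling spaces have the BAP \cite{LP}. This gives \ref{it:d2}, which trivially implies \ref{it:d3}. If $\alpha<1$ then $\lipfree{K^\alpha}=\lip_0(K^\alpha)^*$, and the AP passes from a dual space to its predual \cite[Section 1.e]{LT}, so \ref{it:d3} implies \ref{it:d4}. By Theorem \ref{th:main}, each of \ref{it:d3} and \ref{it:d4} implies \ref{it:d1}.
\end{proof}

Our last application says that H\"older functions on $K$ admit no stable scheme of linear interpolation, however the nodes are chosen. The link between such schemes and the BAP is due to Godefroy \cite{Godefroy_ext}.

\begin{corollary}
Let $K$ be as in Theorem \ref{th:main} and let $0<\alpha\leq1$. Let $N_k\subset K$ be finite sets that contain the base point and satisfy $d(x,N_k)\to0$ for all $x\in K$. If $E_k:\Lip_0(N_k^\alpha)\to\Lip_0(K^\alpha)$ are linear extension operators, then $\norm{E_k}\to\infty$.
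\end{corollary}

\begin{proof}
Let $T_k$ be the restriction of $E_k^*$ to $\lipfree{K^\alpha}$. It takes values in the finite-dimensional space $\lipfree{N_k^\alpha}\subset\lipfree{K^\alpha}$, and it fixes $\delta(y)$ for every $y\in N_k$. Therefore
\[
\norm{T_k\delta(x)-\delta(x)}\leq(\norm{E_k}+1)\,d(x,N_k)^\alpha,\quad x\in K.
\]
If $(E_k)$ had a bounded subsequence, the corresponding operators $T_k$ would converge strongly to the identity. Then $\lipfree{K^\alpha}$ would have the BAP, contrary to Theorem \ref{th:main}.
\end{proof}

Condition \eqref{eq:gauge} covers gauges that are much larger near $0$ than any power of $t$, such as those comparable to $(\log(1/t))^{-5}$. It does not cover every gauge, and we do not know whether some condition of this kind is necessary.

\begin{question}
Given an arbitrary gauge $\omega$, is there a compact metric space $K$ such that $\lipfree{K_\omega}$ fails the AP?
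\end{question}

\begin{thebibliography}{99}

\bibitem{AGPP} R. J. Aliaga, C. Gartland, C. Petitjean and A. Proch\'azka, \emph{Purely 1-unrectifiable metric spaces and locally flat Lipschitz functions}, Trans. Amer. Math. Soc. \textbf{375} (2022), 3529--3567.

\bibitem{APS} R. J. Aliaga, E. Perneck\'a and R. J. Smith, \emph{A solution to the extreme point problem and other applications of Choquet theory to Lipschitz-free spaces}, Trans. Amer. Math. Soc., to appear; arXiv:2412.04312.

\bibitem{AGS} G. Arzhantseva, E. Guentner and J. \v Spakula, \emph{Coarse non-amenability and coarse embeddings}, Geom. Funct. Anal. \textbf{22} (2012), 22--36.

\bibitem{BFT} R. Bonic, J. Frampton and A. Tromba, \emph{$\Lambda$-manifolds}, J. Funct. Anal. \textbf{3} (1969), 310--320.

\bibitem{Ciesielski} Z. Ciesielski, \emph{On the isomorphisms of the spaces $H_\alpha$ and $m$}, Bull. Acad. Polon. Sci. S\'er. Sci. Math. Astronom. Phys. \textbf{8} (1960), 217--222.

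\bibitem{Dalet} A. Dalet, \emph{Free spaces over countable compact metric spaces}, Proc. Amer. Math. Soc. \textbf{143} (2015), 3537--3546.

\bibitem{Davie} A. M. Davie, \emph{The approximation problem for Banach spaces}, Bull. London Math. Soc. \textbf{5} (1973), 261--266.

\bibitem{DeLeeuw} K. de Leeuw, \emph{Banach spaces of Lipschitz functions}, Studia Math. \textbf{21} (1961), 55--66.

\bibitem{Enflo} P. Enflo, \emph{A counterexample to the approximation problem in Banach spaces}, Acta Math. \textbf{130} (1973), 309--317.

\bibitem{Godefroy_survey} G. Godefroy, \emph{A survey on Lipschitz-free Banach spaces}, Comment. Math. \textbf{55} (2015), 89--118.

\bibitem{Godefroy_ext} G. Godefroy, \emph{Extensions of Lipschitz functions and Grothendieck's bounded approximation property}, North-West. Eur. J. Math. \textbf{1} (2015), 1--6.

\bibitem{GK} G. Godefroy and N. J. Kalton, \emph{Lipschitz-free Banach spaces}, Studia Math. \textbf{159} (2003), 121--141.

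\bibitem{GO} G. Godefroy and N. Ozawa, \emph{Free Banach spaces and the approximation properties}, Proc. Amer. Math. Soc. \textbf{142} (2014), 1681--1687.

\bibitem{HLP} P. H\'ajek, G. Lancien and E. Perneck\'a, \emph{Approximation and Schur properties for Lipschitz free spaces over compact metric spaces}, Bull. Belg. Math. Soc. Simon Stevin \textbf{23} (2016), 63--72.

\bibitem{Kalton} N. J. Kalton, \emph{Spaces of Lipschitz and H\"older functions and their applications}, Collect. Math. \textbf{55} (2004), 171--217.

\bibitem{LP} G. Lancien and E. Perneck\'a, \emph{Approximation properties and Schauder decompositions in Lipschitz-free spaces}, J. Funct. Anal. \textbf{264} (2013), 2323--2334.

\bibitem{LT} J. Lindenstrauss and L. Tzafriri, \emph{Classical Banach spaces I: Sequence spaces}, Springer, Berlin, 1977.

\bibitem{MS} V. D. Milman and G. Schechtman, \emph{Asymptotic theory of finite dimensional normed spaces}, Lecture Notes in Math. 1200, Springer, Berlin, 1986.

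\bibitem{OpenAI} OpenAI, \emph{A uniformly discrete counterexample to bounded approximation in Lipschitz-free spaces}, preprint (2026), \url{https://github.com/openai/math}.

\bibitem{Smith} R. J. Smith, \emph{A Choquet theory of Lipschitz-free spaces}, arXiv preprint (2024).

\bibitem{Weaver} N. Weaver, \emph{Lipschitz algebras}, 2nd ed., World Scientific, 2018.

\end{thebibliography}

\end{document}
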